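\documentclass[10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\V}{\mathrm{Var}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bo}{\mathrm{O}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{\bf A Limit Theorem for Binary Search Trees with Random Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Binary search trees are the basic comparison-based dictionaries, and their shape is well understood as long as keys are only inserted. Deletions destroy the classical random model, and their long-term effect has been known mainly from simulations. We analyze a tree with $n$ keys that undergoes $m$ random updates, each a deletion followed by an insertion. Representing the tree by coalescing particles in a dynamic random environment, we prove a law of large numbers for its path length, uniformly in $m$. With Hibbard's deletion algorithm the average depth in the steady state is asymptotic to $\sqrt{2n/(9\pi)}$, as conjectured by Culberson and Munro. With Eppinger's symmetric variant it is asymptotic to $(3\sqrt3/\pi)\log n$, which is less than the $2\log n$ of a freshly built tree.
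\end{abstract}

\section{Introduction}

\emph{Binary search trees} store keys from an ordered set and support searches, insertions and deletions. The first key goes to the root. Each later key is compared with the root, sent left if it is smaller and right otherwise, and inserted recursively. The \emph{path length} is the sum of the depths of all nodes. It measures the cost of searching for every key once. For $n$ keys inserted in random order it is asymptotic to $2n\log n$, and its limit law was the first application of the contraction method \cite{Ro91}.

A central aim of the analysis of algorithms is to carry such results over to realistic inputs with memory. Leckey, Neininger and Szpankowski \cite{LNS15} did so for the path length of tries built from a Markov source. Their model is not preserved by the decomposition at the root, and they overcame this with a system of recurrences. Since a trie is determined by the keys it currently holds, their theorem remains true after any number of random deletions and insertions. A binary search tree, in contrast, remembers keys that are long gone. Under random updates it is a Markov chain for which no usable system of recurrences is known. We study the path length of this chain.

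The problem goes back to 1962, when Hibbard \cite{Hi62} introduced the standard deletion algorithm and showed that a random deletion preserves the random shape of a tree. Knott \cite{Kn75} noticed that this fails once an insertion follows, and his experiments suggested that updates improve the tree. Exact analyses for three and four keys \cite{JK78,BY89} are already intricate. Eppinger's larger simulations \cite{Ep83} showed that the path length first decreases and then grows well beyond its initial value. Culberson and Munro \cite{CM89} conjectured that the average depth in the steady state is asymptotic to $\sqrt{2n/(9\pi)}$. They established the order $\sqrt n$ in a simplified model, in which the deleted key itself is reinserted \cite{CM90}. Eppinger also found that alternating Hibbard's algorithm with its mirror image reduces the path length to about $88\%$ of its initial value. Knuth \cite[Section 6.2.2]{Kn98} records the conjecture and notes that the second observation is unexplained; see also \cite{TD03} and the survey \cite{Pa10}. We are not aware of a proof of either phenomenon in the original model.

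In this paper we prove the conjecture of Culberson and Munro and explain Eppinger's observation: the limiting ratio is $3\sqrt3/(2\pi)=0.8269\ldots$. We also describe the whole passage from the fresh tree to the steady state.

Our approach decomposes the tree by the ages of its nodes instead of at the root. When a key is deleted, its node moves to a neighboring key, so the nodes behave like coalescing random walks. For the leftmost branch this picture is due to Culberson and Munro. We apply it to all nodes, through the description of a search tree by priorities \cite{Vu80,SA96}.

The main obstacle is that the walks move on a random set of keys which itself changes. They are therefore neither Markovian nor independent. We use the preservation of order to enclose each walk between two walks in a fresh environment. This gives a martingale approximation with polylogarithmic error. A recursion over scales then removes the logarithms and shows that the nodes of age at least $T$ have density of order $T^{-1/2}$. As in \cite{NRS05}, such a bound leads to convergence to coalescing Brownian motions, for which the constants can be computed.

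Our results concern the leading order only. We do not treat the variant of the algorithm that handles nodes without a left child separately.\\

\noindent
{\bf Notations:} Logarithms are natural. We write $|I|$ for the length of an interval, $\#A$ for the size of a set and $\|\cdot\|_p$ for the $L_p$ norm. The letters $c,C$ stand for positive constants whose values may differ between occurrences.

\section{Main Results}\label{sec:main}

We first specify the algorithms and the probabilistic model, and then state the theorem.\\

\noindent
{\bf Deletion.} A \emph{right deletion} of the key $x$ works as follows. If the node of $x$ has no right child, it is replaced by its left subtree. Otherwise the successor of $x$ is moved into this node, and the former node of the successor is replaced by its right subtree. This is Hibbard's algorithm, Algorithm 6.2.2D of \cite{Kn98}. A \emph{left deletion} is its mirror image. The \emph{asymmetric rule} uses right deletions only. The \emph{symmetric rule} either alternates between the two or chooses by independent fair coins; we cover both versions.\\

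\noindent
{\bf The update model.} We insert $n$ independent keys with a common atomless distribution into an empty tree. An \emph{update} deletes a uniformly chosen key and then inserts a new independent key with the same distribution. Only the order of the keys matters. Thus they may be strings from a Markov source as in \cite{LNS15}, and in the proofs we take them uniform on $[0,n)$. Let $P_{n,m}$ be the path length after $m$ updates, and put
\[
t:=\max\{1,m/n\},\qquad \kappa:=\frac{3\sqrt3}{2\pi}.
\]

\begin{thm}\label{main_thm}
For the symmetric rule let $\tau:=\min\{t,n^2\}$ and
\[
a_{n,m}:=2n\log n-(1-\kappa)\,n\log\tau .
\]
For the asymmetric rule let $\tau:=\min\{t,n\}$ and
\[
a_{n,m}:=2n\log n-(1-\kappa)\,n\log\tau+\frac13\sqrt{\frac2\pi}\;\tau^{3/2}.
\]
In both cases, as $n\to\infty$,
\[
\sup_{m\ge0}\ \E\left|\frac{P_{n,m}}{a_{n,m}}-1\right|\longrightarrow0 .
\]
In particular, in mean and in probability,
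\[
\frac{P_{n,m}}n\sim\sqrt{\frac{2n}{9\pi}}\quad(\text{asymmetric, } m\ge n^2),\qquad
\frac{P_{n,m}}n\sim\frac{3\sqrt3}{\pi}\log n\quad(\text{symmetric, } m\ge n^3).
\]
\end{thm}

After $n^{1+\beta}$ updates the constant in front of $n\log n$ has thus dropped from $2$ to $2-(1-\kappa)\beta$. Under the symmetric rule this continues up to $\beta=2$. Under the asymmetric rule it continues up to $\beta=2/3$, and the tree deteriorates once $m$ exceeds the order $n^{5/3}(\log n)^{2/3}$.

Section \ref{sec:part} represents the tree by particles. Section \ref{sec:one} treats the motion of a particle and Section \ref{sec:dens} the rate of coalescence. The scaling limit and the constant $\kappa$ are derived in Section \ref{sec:bm}. Theorem \ref{main_thm} is proved in Section \ref{sec:path}.

\section{Stamps and Particles}\label{sec:part}

Give each key a real \emph{stamp} when it is inserted, larger than all earlier stamps. When a key is removed by a right (left) deletion, its successor (predecessor), if there is one, receives the smaller of their two stamps. We count every key among its own ancestors.

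\begin{lem}\label{lem:stamp}
At all times, $y$ is an ancestor of $x$ if and only if $y$ has the smallest stamp in the closed interval between $x$ and $y$.
\end{lem}
\begin{proof}
The lowest common ancestor of $x$ and $y$ lies in this interval and is an ancestor of all its keys. So it suffices to show that stamps increase along every path from the root. Insertions preserve this. Consider a right deletion of $x$. If $x$ has a right child, its successor is a descendant and takes over both the node and the stamp of $x$. Otherwise the successor is an ancestor or does not exist, and no stamp changes. In both cases one node is spliced out and the other nodes keep their stamps. Left deletions are symmetric.
\end{proof}

We embed the updates in continuous time. Take $n$ \emph{slots}, each holding a key and carrying an independent Poisson clock of rate one on $\R$. At a ring, the key of the slot is deleted and a new uniform key is inserted. Each ring has a \emph{mark}, right or left, given by the rule. If the marks alternate, the first one after time $0$ is chosen by a fair coin; by mirror symmetry this does not affect the law of $P_{n,m}$. Extend the keys to $\R$ with period $n$. We call this process the \emph{environment}. Its law is invariant under shifts of time and space. Let $\F_s$ be its history up to time $s$.

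As an auxiliary object we allow $n=\infty$. In this \emph{Poisson environment}, keys are born at rate one per unit length and have independent exponential lifetimes of mean one. The marks are all right for the asymmetric rule, and independent and fair for the symmetric rule.

A \emph{particle} sits on a key until that key is deleted. It then jumps to the nearest remaining key in the direction of the mark, before the new key is inserted. Its jump times form a Poisson process of rate one. For $s\le u$, let $\varphi_{s,u}(x)$ be the position at time $u$ of the particle that sits at time $s$ on the first key $\ge x$. Particles that meet stay together, and they cannot overtake each other. Hence $\varphi_{s,u}$ is non-decreasing and $\varphi_{u,v}\circ\varphi_{s,u}=\varphi_{s,v}$. Put
\[
\mu(s):=\E[\varphi_{0,s}(0)],\qquad A_T:=\varphi_{-T,0}(\R).
\]
Let $A_T^\circ\subseteq A_T$ consist of the positions at time $0$ of those particles from time $-T$ that stay in $[0,n)$. Both sets decrease in $T$. The \emph{age} of a key $y\in[0,n)$ present at time $0$ is
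\[
\alpha(y):=\sup\{T:\,y\in A_T^\circ\}.
\]

Let $-S$ be the time of the $(m+1)$-st ring counted backwards from $0$. Build the initial tree from the keys present just after this ring, in an independent uniform order, with stamps below $-S$. Stamp each later key with its insertion time. The tree at time $0$ is then the tree after $m$ updates, and $P_{n,m}+n$ is the number of pairs $(x,y)$ such that $y$ is an ancestor of $x$. Stamps travel with the particles and are lost at the boundary of $[0,n)$. So there are two kinds of keys at time $0$.
\begin{itemize}
\item If $\alpha(y)<S$, then $y$ has the stamp $-\alpha(y)$.
\item If $\alpha(y)\ge S$, we call $y$ \emph{initial}. Its \emph{weight} is the number of keys at time $-S$ whose particles reach $y$ inside $[0,n)$. Its stamp is the smallest of their stamps.
\end{itemize}

\section{Analysis of a Single Particle}\label{sec:one}

In this section and the next, $T$ is large and all estimates are uniform in $n\ge\sqrt T$. We put $\lambda:=\log^2T$ and $\Lambda:=\lambda(\lambda+3)$. The letter $L$ denotes a fixed power of $\log T$, not always the same. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\bo(T^{-p})$ for every $p$.

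\begin{thm}\label{thm:one}
For every $p\ge1$ and $1\le T\le n^2$,
\begin{equation}\label{eq:mom}
\Big\|\sup_{s\le T}|\varphi_{0,s}(0)-\mu(s)|\Big\|_p\le C_p\sqrt T .
\end{equation}
As $T\to\infty$, we have $\mu(T)\sim T$ for the asymmetric rule and $\sup_{s\le T}|\mu(s)|\le L$ for the symmetric rule.
\end{thm}

We use three elementary properties of the environment, which are proved in the appendix.

\begin{lem}\label{lem:env}
\begin{itemize}
\item[(a)] W.o.p., $|\varphi_{s,u}(x)-x|\le\lambda(u-s+3)$ for all $0\le s\le u\le T$ and $|x|\le2T^2$. For all $T\ge0$, each moment of $\sup_{s\le T}|\varphi_{0,s}(0)|$ is bounded by a polynomial in $T$.
\item[(b)] For each fixed $s$ there is a copy of the environment after time $s$ that is independent of $\F_s$ and w.o.p.\ agrees with the original in $[-T^3,T^3]$ from time $s+\lambda$ on.
\item[(c)] Let $1\le b\le L$. Observe the environment for a time $b$ in two intervals of length $b^2$ that are disjoint modulo $n$. The total variation distance to the same observation of two disjoint intervals in the Poisson environment is $\bo(T^{-1/6})$.
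\end{itemize}
\end{lem}

By the moment bound in (a), exceptional events contribute only $\bo(T^{-p})$ to the expectations below. By Markov's inequality the same holds w.o.p.\ for conditional expectations. We use this without further comment.

Let $\varphi'$ be the flow of the copy in (b). By (a), (b) and monotonicity, w.o.p.\ for all $|x|\le T^2$ and $s+\lambda\le u\le T$,
\begin{equation}\label{eq:sand}
\varphi_{s,u}(x),\ \varphi'_{s,u}(x)\ \in\ \big[\varphi'_{s+\lambda,u}(x-\Lambda),\ \varphi'_{s+\lambda,u}(x+\Lambda)\big].
\end{equation}
Let $X$ be the path of a particle started at a fixed time in $[0,T]$ from a fixed point $x$ with $|x|\le T^{3/2}$. From its starting time on, we associate with it the martingale
\[
M_s:=\E[X_T\mid\F_s]-\mu(T).
\]

\begin{lem}\label{lem:mart}
We have $|\mu(s+u)-\mu(s)-\mu(u)|\le L$ for $s+u\le T$. For each $s$, w.o.p.,
\begin{equation}\label{eq:close}
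|M_s-(X_s-\mu(s))|\le L.
\end{equation}
For $\lambda\le b\le T-s$ we have $M_{s+b}-M_s=\xi+\eta$, where
\begin{equation}\label{eq:incr}
\xi=\varphi'_{s,s+b}(X_s)-X_s-\mu(b),\qquad \E[\eta^2\mid\F_s]^{1/2}\le L\,b^{3/11}\quad\text{w.o.p.}
\end{equation}
\end{lem}
\begin{proof}
Take $x=X_s$ in \eqref{eq:sand}. Given $\F_s$, the two endpoints have means $X_s\mp\Lambda+\mu(u-s-\lambda)$. Together with Lemma \ref{lem:env}(a), which also covers the case $u<s+\lambda$, this gives
\[
|\E[X_u\mid\F_s]-X_s-\mu(u-s)|\le L\quad\text{w.o.p.}
\]
Taking expectations proves the claim on $\mu$. Taking $u=T$ then proves \eqref{eq:close}.

It follows that the increments of $M$ over unit times have $L_{12}$ norm at most $L$. Burkholder's inequality \cite[Chapter 2]{HH80} gives $\|\varphi_{0,u}(0)-\mu(u)\|_{12}\le L\sqrt{u+1}$. Let $W$ be the length of the interval in \eqref{eq:sand} for $x=X_s$ and $u=s+b$. Then $|\eta|\le W+L$ w.o.p. By translation invariance $W$ is independent of $\F_s$, with $\E W=2\Lambda$ and $\|W\|_{12}\le L\sqrt b$. H\"older's inequality yields $\|W\|_2\le\|W\|_1^{5/11}\|W\|_{12}^{6/11}\le L\,b^{3/11}$.
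\end{proof}

\begin{lem}\label{lem:sigma}
In the Poisson environment, $\V(\varphi_{0,b}(0))/b$ converges along the integers to a constant $\sigma^2>0$. For the asymmetric rule, $\mu(b)=b+1$ and $\sigma^2=2$.
\end{lem}
\begin{proof}
Let $X_s=\varphi_{0,s}(0)$ and $v(b):=(\V(X_b)/b)^{1/2}$. Fix an integer $k$ and apply Lemma \ref{lem:mart} with $T=kb$. The orthogonality of martingale increments gives $|v(kb)-v(b)|\le L\,b^{-5/22}$. Hence $v(2^jb)$ converges as $j\to\infty$, and the limit does not change when $b$ is multiplied by an integer. Calling it $\sigma$, we obtain
\begin{equation}\label{eq:rate}
|v(T)-\sigma|\le L\,T^{-5/22}\qquad\text{for large integers }T.
\end{equation}

Next we describe the particle in its own filtration. A jump reveals only the key that is reached and the fact that the interval jumped over is empty. We regard $[0,X_0)$ as jumped over at time $0$. By the strong Markov property of Poisson processes, given the path up to time $s$, the other keys present at time $s$ form a Poisson process of intensity $1-g_s$. Here $g_s(y)=e^{-(s-r)}$ if $y$ was last jumped over at time $r$, and $g_s(y)=0$ if it never was. Consequently, the integrals of $1-g$ over the successive jump intervals are standard exponential variables, independent of each other and of the jump times and directions.

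For the asymmetric rule $g$ vanishes ahead of the particle. So $X_b$ is a sum of $1+N$ standard exponentials, where $N$ is Poisson with mean $b$. Its mean is $b+1$ and its variance is $2b+1$.

It remains to show $\sigma>0$ for the symmetric rule. The integral $\int g_s$ decays at rate one and gains a standard exponential at each jump, so $\E\int g_s=1$. Let $\ell:=0.4\log T$. Call a multiple $s\le T$ of $\ell$ \emph{quiet} if there is no jump in $(s-\ell,s]$. Consider the modified process in which, at each quiet time, all other keys are replaced by a fresh Poisson process of intensity one. The relative entropy of intensity $1-g$ with respect to intensity one is $\int((1-g)\log(1-g)+g)\le\int g^2$. At a quiet time, $\int g_s^2\le e^{-2\ell}\int g_{s-\ell}$. By the chain rule, the relative entropy of the true path with respect to the modified path is at most
\[
(T/\ell)\,e^{-\ell}e^{-2\ell}\longrightarrow0 .
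\]
So their total variation distance tends to zero.

In the modified process, given the jump times, the displacements between consecutive quiet times are independent and symmetric. A piece containing a jump has absolute displacement at least one with probability at least $1/(2e)$, as is seen from its last jump. With probability tending to one there are therefore at least $cT^{0.6}/\ell$ such displacements. Erd\H{o}s' bound \cite{Er45} says that a sum of $k$ numbers of modulus at least one with independent fair signs lies in a given unit interval with probability $\bo(k^{-1/2})$. Thus $X_T$ lies in any given interval of length $T^{0.29}$ with probability $o(1)$, and $\V(X_T)^{1/2}\ge cT^{0.29}$. If $\sigma=0$, then \eqref{eq:rate} would give $\V(X_T)^{1/2}\le LT^{3/11}$, a contradiction.
\end{proof}

From now on $n$ is finite and $b:=\lceil\log^KT\rceil$. The constant $K$ is chosen so large that $\Lambda=o(b)$ and $Lb^{3/11}=o(\sqrt b)$ for the $L$ of Lemma \ref{lem:mart}.

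\begin{prop}\label{prop:cov}
Let $X,\tilde X$ be two paths as above, and let $\Delta,\tilde\Delta$ be the increments of their martingales over $[s,s+b]$. W.o.p.,
\[
\E[\Delta^2\mid\F_s]=(\sigma^2+o(1))\,b,
\]
and $\E[\Delta\tilde\Delta\mid\F_s]=o(b)$ if $X_s-\tilde X_s$ has distance at least $b^2$ from $n\Z$.
\end{prop}
\begin{proof}
By \eqref{eq:incr} we may replace $\Delta,\tilde\Delta$ by $\xi,\tilde\xi$. W.o.p.\ these are bounded by $b^2$ and determined by the fresh environment in the intervals of length $b^2$ centered at $X_s$ and $\tilde X_s$. By Lemma \ref{lem:env}(c), the means, variances and covariance of the displacements differ by $o(1)$ from those in the Poisson environment. There, disjoint intervals are independent and Lemma \ref{lem:sigma} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
For bounded $T$, \eqref{eq:mom} is contained in Lemma \ref{lem:env}(a). For large $T$, observe $M$ at the multiples of $b$. W.o.p.\ its increments are at most $L$ and its conditional variances sum to $\bo(T)$. Rosenthal's martingale inequality \cite[Chapter 2]{HH80}, \eqref{eq:close} and Lemma \ref{lem:env}(a) give \eqref{eq:mom}.

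For the asymmetric rule, the last proof shows $\mu(b)=b+1+o(1)$. The approximate additivity of $\mu$, whose error is $o(b)$, then gives $\mu(T)\sim T$. For the symmetric rule, the particle started from the last key $\le0$ has mean position $-\mu(s)$ by reflection. W.o.p.\ it lies between $\varphi_{0,s}(-\lambda)$ and $\varphi_{0,s}(0)$. Hence $0\le2\mu(s)\le\lambda+o(1)$.
\end{proof}

\section{Analysis of the Density}\label{sec:dens}

Let $\rho(T)$ be the mean number of points of $A_T$ per unit length. It is non-increasing, and $\rho(0)=1$.

\begin{thm}\label{thm:dens}
For $1\le T\le n^2$ we have $\rho(T)\le C/\sqrt T$. Moreover, $\|\#(A_T\cap I)\|_p\le C_p$ for every $p$ and every interval $I$ of length $\sqrt T$.
\end{thm}

The step function $\varphi_{0,s}$ has as many discontinuities per period as it has values. So its discontinuities also have intensity $\rho(s)$, and they are located at keys. For $Z_s(z):=\varphi_{0,s}(z)-\varphi_{0,s}(0)$ with $z>0$ it follows that
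\begin{equation}\label{eq:Z}
\E Z_s(z)=z,\qquad z\rho(s)-z^2\le\Prob(Z_s(z)>0)\le z\rho(s).
\end{equation}
We first show that nearby particles tend to come close, and then that they actually meet.

\begin{lem}\label{lem:occ}
For $0<z\le\sqrt T$ there is a deterministic $s\in[T/2,T]$ such that, for every $p$,
\[
\Prob(Z_s(z)>3b^2)\le Cz/\sqrt T+\bo(T^{-p}).
\]
\end{lem}
\begin{proof}
The martingale $N_s:=\E[Z_T(z)\mid\F_s]$ is non-negative with mean $z$. By \eqref{eq:close}, $|N_s-Z_s(z)|\le b^2$ w.o.p. Let $R:=\sqrt T/4\le n/4$. Define a concave function by $f(x)=x-x^2/(4R)$ on $[0,2R]$ and $f(x)=R$ beyond. Then $f(N_s)$ is a non-negative supermartingale with mean at most $z$.

On the event $2b^2\le N_s\le R$, Proposition \ref{prop:cov} shows that w.o.p.\ $N_{s+b}-N_s$ has conditional variance $(2\sigma^2+o(1))b$. This increment is w.o.p.\ smaller than $R$ in modulus. So the conditional mean of $f(N)$ drops by at least $cb/R$. Summing over the multiples $s$ of $b$ in $[0,T-b]$, we get
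\[
\sum_s\Prob(2b^2\le N_s\le R)\le CzR/b+\bo(T^{-p}).
\]
Choose the smallest term with $s\ge T/2$ and add $\Prob(N_s>R)\le z/R$.
\end{proof}

\begin{lem}\label{lem:seed}
For every $p$ we have $\rho(U)=o(\log^{-p}U)$ as $U\to\infty$ with $U\le n^2$.
\end{lem}
\begin{proof}
Let $r$ be large with $T:=r^6\le n^2$, and suppose that $\rho(u)\ge2/r$. The set $\varphi_{0,u}(\R)\cap[0,r)$ has mean size at least two, and w.o.p.\ size at most $2r$. So it has at least two points with probability at least $1/(3r)$. Take $s$ from Lemma \ref{lem:occ} with $z=r$. Except with probability $\bo(r^{-2})$, the interval $J=[\varphi_{u,u+s}(0),\varphi_{u,u+s}(r)]$ has length at most $3b^2$ and contains $k\le6b^2$ keys at time $u+s$.

We now prescribe the next unit of time. No key is inserted into $J$, and the rightmost key of $J$ stays. The $i$-th of the other keys is deleted during the subinterval $[(2i-1)/(2k),\,i/k]$, with the mark right. This has conditional probability at least $(c/k)^ke^{-Cb^2}\ge e^{-L}$. If the marks alternate, the rings of the remaining slots in the gaps between these subintervals make each mark right with conditional probability at least $1/3$, so the bound holds in that case too. All particles in $J$ then end on the same key.

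Hence, with probability at least $e^{-L}/(4r)$, two particles of $\varphi_{0,u}(\R)\cap[0,r)$ have merged by time $u+T+1$. Summing over $\lfloor n/r\rfloor$ disjoint intervals gives
\[
\rho(u+T+1)\le\rho(u)-e^{-L}/(8r^2).
\]
Since $\rho(0)=1$, there is a constant $K'>1$ such that $\rho(U)\le2/r$ for $U\ge\exp(\log^{K'}r)$. Take $r=\exp((\log U)^{1/K'})$, for which $r^6\le U\le n^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dens}]
Let $3T\le n^2$ and $z:=T^{-2}$, and take $s$ from Lemma \ref{lem:occ}. We apply \eqref{eq:sand} at time $s$, with time horizon $3T$. On the event $0<Z_s(z)\le3b^2$, the two particles are enclosed by two fresh particles started at distance at most $L$. By \eqref{eq:Z},
\[
z\rho(3T)-z^2\le\Prob(Z_{3T}(z)>0)\le Cz/\sqrt T+z\rho(s)\cdot L\rho(T)+\bo(T^{-p}).
\]
Thus $\rho(3T)\le C/\sqrt T+L\rho(T/2)^2$. With Lemma \ref{lem:seed}, this gives $\rho(6U)\le C/\sqrt U+\rho(U)/6$ for all large $U\le n^2/6$. The first assertion follows by induction.

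For the second we may assume that $T$ is large and $I=[0,\sqrt T]$. Let $N:=\#(A_T\cap I)$, let $p$ be an integer and let $4\le r\le\sqrt T$. Start two particles at time $-T$ from $\pm r\sqrt T-\mu(T)$. By \eqref{eq:mom}, with probability $1-\bo(r^{-p})$ they end on opposite sides of $I$, and at each time $-u$ they lie in
\[
J_u:=-\mu(u)+[-2r\sqrt T,2r\sqrt T].
\]
Suppose that this happens and that $N>r^2$. Then, for each $u=iT/p$ with $1\le i\le p$, the map $\varphi_{-u,-u+T/(2p)}$ has at least $r^2-1$ discontinuities in $J_u$. By the first assertion and Markov's inequality, each of these $p$ events has probability $\bo(1/r)$. They concern time intervals more than $\lambda$ apart. By Lemma \ref{lem:env}(a) and (b), their intersection has probability $\bo(r^{-p})+\bo(T^{-p})$. So $\Prob(N>r^2)=\bo(r^{-p})$. For $r>\sqrt T$ this also holds, because $N$ is at most the number of keys in $I$.
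\end{proof}

\section{The Brownian Limit}\label{sec:bm}

Coalescing Brownian motions are standard Brownian motions that move independently until they meet and together afterwards. The Brownian web \cite{Ar79,TW98,FINR04} consists of such paths started from all points of space and time. Let $\A_u$ be the set of positions at time $0$ of the paths started at time $-u$. We use the following facts; see \cite[Section 2]{SSS17}.\\

\noindent
{\bf Properties of $\A_u$:}
(1) The sets $\A_u$ decrease in $u$. Each is locally finite with intensity $(\pi u)^{-1/2}$. For fixed $u$, it is almost surely exhausted by the paths started from rational points at time $-u$.\\
(2) The law of the family $(\A_u)_{u>0}$ is invariant under shifts and reflection of space, and $(\A_{c^2u})_{u>0}$ has the law of $(c\A_u)_{u>0}$.\\
(3) There are dual coalescing Brownian motions $\hat B_x$, started from the points $x\in\R$, with the following property. For fixed $x<y$ and $u$, almost surely $\A_u\cap(x,y)\ne\emptyset$ if and only if $\hat B_x$ and $\hat B_y$ have not met by time $u$.\\

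Define the age of a point $y$ as $\sup\{u:y\in\A_u\}$. By (3), the largest age in $(x,y)$ is the meeting time of $\hat B_x$ and $\hat B_y$. Since planar Brownian motion does not hit points, the meeting times belonging to disjoint rational intervals differ. So all ages are distinct almost surely. Distant paths are independent until they meet, so the family $(\A_u)$ is mixing under shifts of space.

\begin{thm}\label{thm:bm}
Let $T\to\infty$ with $T=o(n^2)$. For finitely many $u>0$, the sets $A_{uT}/(\sigma\sqrt T)$ converge jointly in distribution, as counting measures, to the sets $\A_u$. Moreover,
\begin{equation}\label{eq:sharp}
\rho(T)\sim\frac1{\sigma\sqrt{\pi T}},
\end{equation}
and $\#(A_T\cap I)/(|I|\rho(T))\to1$ in $L_1$ for intervals with $|I|/\sqrt T\to\infty$.
\end{thm}

\begin{lem}\label{lem:fdd}
Let $T\to\infty$ with $T=o(n^2)$. Start finitely many particles $X^i$ at the times $-u_iT$ from the points $x_i\sigma\sqrt T-\mu(u_iT)$. Then the paths
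\[
s\mapsto\big(X^i_{sT}+\mu(-sT)\big)/(\sigma\sqrt T),\qquad -u_i\le s\le0,
\]
converge jointly to coalescing Brownian motions $B^i$. The indicators of $X^i_0=X^j_0$ converge along with them to those of $B^i_0=B^j_0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:mart} we may replace the paths by their martingales, observed in steps of length $b$. The increments are w.o.p.\ at most $L=o(\sqrt T)$, and their conditional variances are given by Proposition \ref{prop:cov}. By the martingale invariance principle \cite[Chapter 4]{HH80}, each coordinate converges to a Brownian motion.

By \eqref{eq:mom} and Proposition \ref{prop:cov}, any joint subsequential limit is a continuous martingale in which $B^i$ and $B^j$ have zero covariation until they meet. Here we use that the period $n$ is much larger than $\sqrt T$. Since order is preserved, $B^i-B^j$ is a martingale of constant sign, and so it stays at zero once it gets there. L\'evy's characterization, applied between successive meeting times, identifies the limit.

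Almost surely, $B^i_0=B^j_0$ implies $B^i_{-\eps}=B^j_{-\eps}$ for some $\eps>0$. If two particles are within $\delta\sqrt T$ of each other at time $-\eps T$, then by \eqref{eq:sand}, \eqref{eq:Z} and Theorem \ref{thm:dens} they are distinct at time $0$ with probability at most $C\delta/\sqrt\eps+o(1)$. Letting $\delta\to0$ and then $\eps\to0$ proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bm}]
Fix $\eps\in(0,1)$ and let $q(x):=\Prob(Z_{(1-\eps)T-\lambda}(x)>0)$. Two independent Brownian motions started at distance $x$ stay apart up to time $u$ with probability at most $x/\sqrt{\pi u}$. As $q$ is monotone and bounded by one, Lemma \ref{lem:fdd} gives, uniformly in $x>0$,
\[
q(x)\le\frac{x}{\sigma\sqrt{\pi(1-\eps)T}}+o(1).
\]
Take $z=T^{-2}$ and apply \eqref{eq:sand} at time $\eps T$. By \eqref{eq:Z},
\begin{align*}
z\rho(T)&\le\E\big[\Ind_{\{Z_{\eps T}(z)>0\}}\,q(Z_{\eps T}(z)+2\Lambda)\big]+\bo(z^2)\\
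&\le\frac{z}{\sigma\sqrt{\pi(1-\eps)T}}+o(1)\,z\rho(\eps T)+\bo(z^2).
\end{align*}
With Theorem \ref{thm:dens} and $\eps\to0$, this proves the upper bound in \eqref{eq:sharp}.

Now fix a bounded window in the rescaled coordinates. Finitely many particles started at time $-uT$ produce a subset of $A_{uT}$. By Lemma \ref{lem:fdd} these subsets converge as counting measures, jointly for finitely many $u$, to the corresponding subsets of the $\A_u$. By property (1), the starting points can be chosen so that the limiting subset misses an arbitrarily small expected number of points of $\A_u$ in the window. Fatou's lemma gives the lower bound in \eqref{eq:sharp}. Together with the upper bound, it also shows that the expected number of points of $A_{uT}$ missed in the window is asymptotically just as small. This proves the convergence of the sets.

Finally, cut $I$ into pieces of length $k\sigma\sqrt T$. The count in one piece converges in distribution to $\#(\A_1\cap[0,k])$ and is uniformly integrable by Theorem \ref{thm:dens}. The last assertion follows from the $L_1$ ergodic theorem as $k\to\infty$.
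\end{proof}

Let $\mathcal D(x)$ be the number of points $y$ with age in $[1,2)$ that are older than all points between $x$ and $y$.

\begin{prop}\label{prop:kappa}
We have $\E[\mathcal D(0)]=\kappa\log2$.
\end{prop}
\begin{proof}
Call $y>0$ a record if it is older than all points in $(0,y)$. There is a record in $(1,1+\delta)$ if and only if $\hat B_0$ and $\hat B_1$ meet before $\hat B_1$ and $\hat B_{1+\delta}$ do.

Project these three paths onto the plane orthogonal to $(1,1,1)$. Up to the first meeting we obtain a planar Brownian motion in a wedge of angle $\pi/3$, whose distances to the two sides are proportional to the two gaps. Its initial angle $\theta$ from the side $\hat B_1=\hat B_{1+\delta}$ satisfies $\sin\theta=\delta\sin(\pi/3-\theta)$. The angle is a bounded harmonic function, so the other side is hit first with probability
\[
\frac3\pi\,\theta=\frac3\pi\arctan\frac{\sqrt3\,\delta}{2+\delta}\sim\kappa\delta\qquad(\delta\to0).
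\]
Partition $[1,e]$ into $2^k$ intervals of equal logarithmic length. By scaling and monotone convergence, the mean number of records in $[1,e]$ is $\kappa$.

The mean measure of the pairs $(y,u)$, consisting of a record and its age, is invariant under $(y,u)\mapsto(cy,c^2u)$. In the coordinates $(\log y,u/y^2)$ it is therefore the product of Lebesgue measure and a measure of total mass $\kappa$. For fixed $u/y^2$, the condition $1\le u<2$ confines $\log y$ to an interval of length $\frac12\log2$. Adding both sides of the origin gives the assertion.
\end{proof}

\section{Asymptotics of the Path Length}\label{sec:path}

It suffices to prove Theorem \ref{main_thm} along an arbitrary sequence $m=m(n)$. Since $P_{n,m}\le n^2$, we may ignore events of probability $\bo(n^{-2})$. Sums over keys $x$ are estimated by cutting $[0,n)$ into unit intervals. The number of keys in a unit interval has bounded moments, so by H\"older's inequality, moment bounds for the supremum over a unit interval carry over to such sums.

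We begin with the ancestors whose ages lie in one dyadic range. Let $D_T(x)$ be the number of keys $y$ with $T\le\alpha(y)<2T$ that have the largest age between $x$ and $y$. Let $G_T(x)$ be the number of points of $A_T$ between the nearest points of $A^\circ_{8T}\cup\{0,n\}$ on either side of $x$. Then $D_T\le G_T$.

\begin{lem}\label{lem:G}
Let $1\le T\le n^2/8$, and restrict to $x\ge10T$ for the asymmetric rule. The supremum of $G_T(x)$ over any unit interval has all moments bounded. For bounded $T$ this holds without restriction on $x$, and with all keys counted in place of $A_T$.
\end{lem}
\begin{proof}
For bounded $T$, the set $A_{8T}^\circ$ contains the key of every slot that has not rung since time $-8T$, and the claim follows from binomial tail bounds.

Let $T$ be large, and let $J$ be an interval of length $k\sqrt T$ with $k\ge1$. Assume $J\subset[0,n)$ for the symmetric rule and $J\subset[9T,n)$ for the asymmetric rule. Start a particle at time $-8T$ from the center of $J$ minus $\mu(8T)$. By Theorem \ref{thm:one}, with probability $1-\bo(k^{-p})$ it stays in $[0,n)$ and ends in $J$.

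If the gap around $x$ extends farther than $10k\sqrt T$ on one side, then the adjacent interval of length $k\sqrt T$ on that side is such a $J$ and misses $A^\circ_{8T}$. Thus the extent of the gap, divided by $\sqrt T$, has bounded moments. The same applies to the gaps beyond the two ends of a unit interval. The lemma follows from Theorem \ref{thm:dens} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{prop:scale}
Let $T\to\infty$, with $T=o(n^2)$ for the symmetric rule and $T=o(n)$ for the asymmetric rule. Then
\[
\frac1n\sum_xD_T(x)\longrightarrow\kappa\log2\quad\text{in }L_1 .
\]
The sum is over all keys for the symmetric rule, and over the keys $x\ge20T$ for the asymmetric rule.
\end{prop}
\begin{proof}
Cut $[0,n)$ into blocks of length $k\sigma\sqrt T$. By Lemma \ref{lem:G} we may discard a vanishing fraction of them. So we only consider blocks whose distance from $\{0,n\}$ is much larger than $\sqrt T+|\mu(2T)|$.

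With probability $1-o(1)$, two particles started at time $-2T$ stay in $[0,n)$ and end on opposite sides of such a block, at distances much larger than $\sqrt T$ from it. They enclose all paths that end between them. In that range $A^\circ_{uT}=A_{uT}$ for $u\le2$.

On the block, the function $D_T$ is determined by the nearest points of age at least $2T$ outside the block, and by the positions and relative ages of the points of age at least $T$ between them. In the Brownian limit there are finitely many such points, and their ages are distinct. A fine finite grid of values $u\in[1,2]$ separates the ages below $2$ with probability close to one. Also, the rescaled counting measure of the keys tends to Lebesgue measure. By Theorem \ref{thm:bm}, the sum of $D_T$ over the block, divided by the length of the block, converges in distribution to $k^{-1}\int_0^k\mathcal D(x)\,dx$. It is uniformly integrable by Lemma \ref{lem:G}. Now let $k\to\infty$, and use the $L_1$ ergodic theorem and Proposition \ref{prop:kappa}.
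\end{proof}

Let $\gamma(x):=n^2/\log n$ for the symmetric rule and $\gamma(x):=x/10$ for the asymmetric rule. Let $T(x)$ be the largest power of two not exceeding $\max\{1,\min\{t/2,\gamma(x)\}\}$. An ancestor $y$ of $x$ that is not initial is called \emph{young} if $\alpha(y)<T(x)$, and \emph{old} otherwise.

Fix $\eps\in(0,1/100)$ and put $d:=n^\eps\sqrt\tau$. The following statements hold with probability $1-\bo(n^{-2})$, and we assume them from now on.
\begin{itemize}
\item[(E1)] $S\le(1+\eps)t$, and $S\ge(1-\eps)t$ if $m\ge n$.
\item[(E2)] At the times $0$ and $-S$, every interval $I$ with $|I|\ge\log^2n$ contains between $(1-\eps)|I|$ and $(1+\eps)|I|$ keys.
\item[(E3)] If $2\tau\le n^2$, then $|\varphi_{s,u}(x)-x-\mu(u-s)|\le d$ for all $x$ and all $-2\tau\le s\le u\le0$.
\end{itemize}
The first two are Chernoff bounds. For integers $s$ and $x$, the third follows from \eqref{eq:mom} with $p$ large. It extends to all $s$ and $x$ by monotonicity and Lemma \ref{lem:env}(a) with $T=n^2$.

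\begin{lem}\label{lem:init}
Given the environment, each key has on average at most $2+2\log n$ initial ancestors. Assume $t\le2n^2/\log n$ for the symmetric rule and $t\le n/\log n$ for the asymmetric rule. Then the number of pairs $(x,y)$ with $y$ an initial ancestor of $x$ is $2n\log(n/\sqrt t)+o(n\log n)$ in $L_1$.
\end{lem}
\begin{proof}
Condition on the environment. Let $w_1,w_2,\ldots$ be the weights of the initial keys $\ge x$, from left to right, and let $W_j:=w_1+\dots+w_j$. The order of the initial stamps is uniform. Hence the $j$-th of these keys is an ancestor of $x$ with probability $w_j/W_j$, independently for different $j$. Since $w_j/W_j\le\log(W_j/W_{j-1})$ for $j\ge2$, the sum of these probabilities is at most $1+\log n$. The left side is treated in the same way. This proves the first claim, and shows that the conditional variances are $\bo(\log n)$.

For the second claim it now suffices to estimate $\sum_jw_j/W_j$ for $x\in[\delta n,(1-\delta)n]$, with $\delta>0$ fixed. By (E2) and (E3), all weights are at most $3d$. If $d\le\delta n/10$, their total is at least $\delta n/2$. Therefore
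\[
\sum_j\frac{w_j}{W_j}\ge\sum_j\log\frac{W_j+3d}{W_{j-1}+3d}\ge\log\frac n{\sqrt t}-\eps\log n-\bo(1).
\]
If $d>\delta n/10$, the resulting lower bound is trivial.

For the upper bound let $h:=\sqrt t\,(\log n)^{1/4}=o(n)$. By Theorem \ref{thm:dens}, the number of initial keys in $[\lfloor x\rfloor,\lfloor x\rfloor+h]$ has $L_2$ norm $\bo((\log n)^{1/4})$. Start two particles at time $-2t$ from $\lfloor x\rfloor+ih/3-\mu(2t)$, $i=1,2$. By Theorem \ref{thm:one}, with probability $1-o(1)$ they stay in $[0,n)$, keep a distance of at least $h/10$, and end in $[x,\lfloor x\rfloor+h]$. All keys between them at time $-S$ contribute to the weight of this interval. That weight is at least one, and by (E2) it is at least $\sqrt t/\log^3n$. So the terms beyond the interval sum to at most $\log(n/\sqrt t)+3\log\log n$. As $\eps$ and $\delta$ are arbitrary, the lemma follows.
\end{proof}

For the asymmetric rule it remains to count the old ancestors near the left end. Most of them lie on the leftmost branch.

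\begin{lem}\label{lem:spine}
For the asymmetric rule, the number of pairs $(x,y)$ with $x<5t$ and $y$ an old ancestor of $x$ is
\[
\frac13\sqrt{\frac2\pi}\;\tau^{3/2}+o(\tau^{3/2})+\bo(n)\quad\text{in }L_1 .
\]
\end{lem}
\begin{proof}
Suppose first that $t\le\sqrt n$. The particle started at time $-2t$ from $5t$ ends on an initial key in $[5t,C\sqrt n]$. All the pairs lie to its left, so there are $\bo(n)$ of them.

Now let $t>\sqrt n$. Then $d\le\tau^{0.52}$, and we put $z_0:=\tau^{0.7}$. For constants $a,a'>0$ define
\[
\Sigma(a,a'):=\sum_{\text{keys }y\in[z_0,\,a'\tau]}y\,\Ind_{\{y\in A_{ay}\}}.
\]
Cut $[\delta\tau,a'\tau]$ into finitely many short intervals, use the monotonicity of $A_T$ on each, and apply Theorem \ref{thm:bm} with $\sigma^2=2$. By Theorem \ref{thm:dens}, the part $y<\delta\tau$ has mean $\bo((\delta\tau)^{3/2})$. We obtain, in $L_1$,
\begin{equation}\label{eq:Sigma}
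\frac{\Sigma(a,a')}{\tau^{3/2}}\longrightarrow\int_0^{a'}\frac{y\,dy}{\sqrt{2\pi ay}}=\frac13\sqrt{\frac2{\pi a}}\;(a')^{3/2}.
\end{equation}
Particles move only to the right, and $\mu(T)\sim T$. Hence (E3) has two consequences.
\begin{itemize}
\item[(i)] A path that ends at $y\le(1+3\eps)\tau$ is negative at time $-(1+\eps)\max\{y,z_0\}$, if it has started by then. So $\alpha(y)\le(1+\eps)\max\{y,z_0\}$.
\item[(ii)] For $z_0\le z<n$, the interval $[z-2d,z]$ contains a key of age at least $T:=\min\{(1-\eps)z,2t\}$. To see this, start a particle at time $-T$ from $z-d-\mu(T)>0$.
\end{itemize}

\emph{Upper bound.} In each pair we have $y\in A_{T(x)}$ with $T(x)\ge x/20$. By Theorem \ref{thm:dens}, the mean number of pairs with $|x-y|\le2d$ is $\bo(d\sqrt\tau\log^2n)=o(\tau^{3/2})$. If $y<2z_0$, then (i), (ii) and Lemma \ref{lem:stamp} force $x<4z_0$, which leaves $\bo(\tau^{1.4})$ pairs.

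In every other pair, an interval as in (ii), with $z=y$ or $z=y+2d$, lies between $x$ and $y$. Thus $\alpha(y)\ge\min\{(1-\eps)y,2t\}$. Since $\alpha(y)<S$, it follows that $y\in A_{(1-\eps)y}$ and $y\le(1+3\eps)\tau$. Applying (i) and (ii) once more gives $x\le(1+3\eps)y$. By (E2), there are at most $(1+5\eps)\,\Sigma(1-\eps,1+3\eps)$ such pairs.

\emph{Lower bound.} Let $z_0\le y\le(1-2\eps)\tau$ and $y\in A_{(1+\eps)y}$. By (i), a path ending at $y$ crosses $0$ at some time $s>-S$. It lands on the smallest key of the tree, whose stamp is less than $s$, and then stays in $[0,n)$. So the stamp of $y$ is less than $s$. Every other stamp less than $s$ is at that moment to the right of the path, and so cannot end to the left of $y$. By Lemma \ref{lem:stamp}, $y$ is an ancestor of all keys $x<y$.

This gives at least $(1-\eps)\,\Sigma(1+\eps,1-2\eps)$ pairs. By Lemmas \ref{lem:G} and \ref{lem:init}, the mean number of them in which $y$ is young or initial is $\bo(\tau\log n)=o(\tau^{3/2})$. The lemma follows from \eqref{eq:Sigma} as $\eps\to0$.
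\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
We count the three kinds of ancestors. All error terms are in $L_1$.

\emph{Young ancestors.} Those of age less than one contribute $\bo(n)$ by Lemma \ref{lem:G}. The other young ancestors of $x$ are counted by the $D_T(x)$, where $T$ runs over the powers of two with $2T\le T(x)$. Proposition \ref{prop:scale} applies uniformly to those $T$ with $\log n\le T\le\tau/(4\log n)$. There are $\bo(\log\log n)$ other values of $T$, and each contributes $\bo(n)$. So the young ancestors contribute
\[
\kappa\,n\log\tau+o(n\log n).
\]

\emph{Old ancestors.} If $t/2\le\gamma(x)$, then $8T(x)\ge2t\ge S$, so all points of $A^\circ_{8T(x)}$ are initial. Such a key $x$ has at most $G_{T(x)}(x)$ old ancestors, which contributes $\bo(n)$ in total. For the asymmetric rule, the remaining keys are those with $x<5t$, and they are covered by Lemma \ref{lem:spine}.

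For the symmetric rule the remaining case is $t>2n^2/\log n$. Then all old and all initial ancestors lie in $A_{n^2/(2\log n)}$. By Theorem \ref{thm:dens} they contribute $\bo(n\sqrt{\log n})$, and in this case $\log(n/\sqrt\tau)=o(\log n)$.

\emph{Initial ancestors.} By the last remark and Lemma \ref{lem:init}, they contribute
\[
2n\log(n/\sqrt\tau)+o(n\log n),
\]
except possibly for the asymmetric rule with $t>n/\log n$. In that case both their contribution and this expression are $\bo(n\log n)=o(\tau^{3/2})$.

Since $\kappa\log\tau+2\log(n/\sqrt\tau)=2\log n-(1-\kappa)\log\tau$, the three contributions add up to $a_{n,m}+o(a_{n,m})$.
\end{proof}

\section*{Appendix}
\subsection*{Estimates for the Environment}

\begin{proof}[Proof of Lemma \ref{lem:env}]
Proof of (a): A key that stays throughout the time interval $[i,i+1]$ cannot be passed by any particle during that time. An interval of length $r/2\le n$ contains no such key with probability at most $e^{-r/(2e)}$. Take $r=\lambda$ and a union bound over the integers $0\le i\le T$ and a partition of $[-T^3,T^3]$ into such intervals. Then w.o.p.\ each point is within $\lambda$ of the next key, and no particle moves by more than $\lambda$ during any $[i,i+1]$. This is the first claim.

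For $1\le r\le n$, the same argument bounds the probability of $\sup_{s\le T}|\varphi_{0,s}(0)|>r(T+3)$ by $C(T+1)^2e^{-cr}$. By monotonicity this probability is at most $C(T+1)^2e^{-c\sqrt r}$ for $r\le100n^2$. For larger $r$ the same bound holds, because each jump has length at most $n$ and the number of jumps is Poisson with mean $T$. The moment bound follows.\\

\noindent
Proof of (b): Replace the keys present at time $s$ by independent ones, and keep all later rings, insertions and marks. In the Poisson environment, give the replacement keys independent lifetimes and marks. Consider the keys of time $s$, original or new, that lie in $[-T^3,T^3]$ and survive until $s+\lambda$. Their mean number is at most $4T^3e^{-\lambda}$. This proves the claim unless the marks alternate.

With alternation, the copy still depends on $\F_s$ through the mark of the next ring. Except with probability $e^{-\lambda/2}$, the last ring of the first slot before $s+\lambda$ occurs after $s+\lambda/2$. Given that ring, the number of earlier rings of this slot after time $s$ is Poisson with mean at least $\lambda/2$. Its parity is therefore fair up to an error $e^{-\lambda}$. These rings affect the environment after $s+\lambda$ only by reversing all marks. So the conditional law of the copy after $s+\lambda$, given $\F_s$, is within $2e^{-\lambda/2}$ of the stationary law in total variation. A maximal coupling gives the required copy.\\

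\noindent
Proof of (c): We observe the keys in the two intervals, with their lifetimes truncated to the time window. The mean measure of this point process is the same as in the Poisson environment. The slots are independent. Each contributes a key with probability $\bo(b^3/n)$, and more than one with probability $\bo(b^6/n^2)$. The usual Poisson coupling, slot by slot, bounds the total variation distance by $\bo(b^6/n)$. This includes the marks unless they alternate.

With alternation, the observed deletions are at least $n^{-1/2}$ apart in time, except with probability $\bo(b^6/\sqrt n)$. Condition on the contributing slots. The other slots then ring as a Poisson process whose rate is w.o.p.\ at least $n/2$. So the parities of the numbers of rings between successive observed deletions are independent and fair, up to an error $e^{-\sqrt n}$ each. The total error is $\bo(n^{-1/3})$, and $n\ge\sqrt T$.
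\end{proof}

\end{document}
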